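\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,width=15.1cm,height=22.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Ch}{CC}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sec}{Sec}

\title{Computing Polar Degrees of Severi Varieties}
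\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Severi variety of plane curves of degree $d$ with $\delta$ nodes has $2\delta+1$ polar degrees. The first is the Severi degree, and the last is the degree of a secant variety of a Veronese surface. We extend the node polynomials to all polar degrees and show that their common threshold is exactly $d=\delta-1$ for every $\delta\ge8$. We then go past the threshold. For irreducible curves we give a finite formula for all polar degrees, valid for every $\delta$ if $d$ is prime, and for $\delta\le d(d+3)/6$ in general, with one classical exception. This determines the degrees of all secant varieties of all Veronese surfaces.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection*{Node Polynomials and Polar Degrees}

The curves of degree $d$ in the complex plane $S=\PP^2$ form a projective space $B_d$. We write
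\[
r=\dim B_d=\tfrac{d(d+3)}2,\qquad p=\tfrac{(d-1)(d-2)}2 .
\]
The \emph{Severi variety} $V^{d,\delta}\subset B_d$ is the closure of the set of possibly reducible curves with $\delta$ nodes and no other singularities. For $\delta\le p$, the irreducible curves form one component $V_{d,g}$, where $g=p-\delta$ \cite{Ha}.

S.~Fomin and G.~Mikhalkin \cite{FM} proved that the degree $N^{d,\delta}$ of $V^{d,\delta}$ agrees with a \emph{node polynomial} $N_\delta(d)$ for large $d$. F.~Block \cite{Bl} computed these polynomials and their thresholds for $\delta\le14$, and showed that $d\ge\delta$ always suffices. Polynomiality is now known on all surfaces \cite{Tz,KST} and in families \cite{La}. For the plane, S.~Kleiman and V.~Shende \cite{KS} proved it in the range $\delta\le 2d-2$.

The degree is only the first of the projective characters of a variety. Let $V\subsetneq\PP^r$ have codimension $c$. Its conormal variety in $\PP^r\times\check\PP^r$ is the closure of the set of pairs consisting of a smooth point and a tangent hyperplane. The \emph{polar degree} $\mu_k(V)$ is the integral of $H^{r-c-k}\check H^{c+k-1}$ over the conormal variety, where $H$ and $\check H$ are the hyperplane classes. Thus $\mu_0=\deg V$, and the last nonzero $\mu_k$ is the degree of the dual variety. For $V=\PP^r$ we put $\mu_0=1$ and $\mu_k=0$ for $k>0$. We study the following question.

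\smallskip
\begin{center}
\emph{What are the polar degrees $N^{d,\delta}_k=\mu_k(V^{d,\delta})$ of the Severi varieties?}
\end{center}
\smallskip

The conormal space at a $\delta$-nodal curve is spanned by the evaluations at its nodes. Hence the dual of $V^{d,\delta}$ lies in the secant variety $\Sec_{d,\delta}$ of the $d$th Veronese surface, that is, the closure of the set of sums of $\delta$ $d$th powers of ternary linear forms. In particular $N_k^{d,\delta}=0$ for $k>2\delta$.

\subsection*{Main Results}

Throughout we put $t=q/(1+q)^2$, and we re-expand Laurent series in $q$ as Laurent series in $t$. Let $\lambda_1,\dots,\lambda_n$ be the Chern roots of the tautological bundle $\cO(d)^{[n]}$ on the Hilbert scheme $S^{[n]}$. The \emph{polar node polynomial} $N_{\delta,k}(d)$ is the coefficient of $s^{\delta+k}t^\delta$ in
\begin{equation}\label{eq:poly}
(1+q)^{-d(d-3)}\sum_{n\ge0}q^n\int_{S^{[n]}}c\big(T^*S^{[n]}\big)\prod_{i=1}^n\frac{s+(1+s)\lambda_i}{1-(1+s)\lambda_i}.
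\end{equation}

\begin{theorem}\label{thm:poly}
The logarithm of \eqref{eq:poly} is quadratic in $d$, so each $N_{\delta,k}(d)$ is a polynomial. For $0\le k\le2\delta$ we have $N^{d,\delta}_k=N_{\delta,k}(d)$, provided that
\[
d\ge\max(\delta-1,5)\qquad\text{or}\qquad \delta+k\le2d-2 .
\]
\end{theorem}

The case $k=0$ gives the node polynomials, with the threshold of \cite{KS}. The bound $d\ge\delta-1$ for the full list of polar degrees is optimal for every $\delta\ge8$.

\begin{theorem}\label{thm:sharp}
Let $d\ge6$ and $\delta=d+2$. Then
\[
N^{d,\delta}_{2\delta}-N_{\delta,2\delta}(d)=(-1)^{d+1}\,[y^2]\,(1-2y)^{-(r-3\delta+2)}(1-y)^{-\binom{d+4}2}\ne0 .
\]
\end{theorem}

Our main result applies far beyond the threshold. Let $P_{d,n}$ be the moduli space of stable pairs of degree $d$ and Euler characteristic $n$ on the total space of $K_S$. It maps to $B_d$. We take its virtual class equivariantly for the scaling of the fibers of $K_S$, and set the equivariant parameter equal to $1$. Define numbers $n_{d,g,i}$, for $g\in\mathbb Z$, by
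\begin{equation}\label{eq:log}
\log\Big(1+\sum_{d\ge1}\sum_{n}z^dq^n\int_{[P_{d,n}]^{\vir}}e^{uH}\Big)=\sum_{d,g,i}n_{d,g,i}\,z^d\,t^{1-g}\,\frac{u^i}{i!}.
\end{equation}
Each integral here is an explicit finite sum over chains of monomial ideals; see Proposition~\ref{prop:sum}.

\begin{theorem}\label{thm:main}
Let $0\le\delta\le p$ and $g=p-\delta$. Suppose that $d$ is prime, or that $\delta\le d(d+3)/6$ and $(d,\delta)\ne(6,9)$. Then, for $0\le k\le r-\delta$,
\[
\mu_k(V_{d,g})=\sum_{i\ge a}\binom{i+1}{a+1}\,n_{d,g,i},\qquad\text{where } a=r-\delta-k .
\]
\end{theorem}

\begin{corollary}\label{cor:secant}
Let $d\ge5$, $1\le\delta\le r/3$ and $(d,\delta)\neq(6,9)$. Then
\[
\deg\Sec_{d,\delta}=N^{d,\delta}_{2\delta}=\sum_{i\ge r-3\delta}\binom{i+1}{r-3\delta+1}\,n_{d,\,p-\delta,\,i}.
\]
\end{corollary}

This accounts for all secant varieties of Veronese surfaces. For $d\ge5$ and $3\delta>r$ the secant variety fills its ambient space \cite{AH}. The variety $\Sec_{6,9}$ is the catalecticant hypersurface, of degree $10$, and the cases $d\le4$ are classical; see \cite{ES,LO}.

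The proofs rest on a computation of the characteristic cycle that stable pairs induce on $B_d$, including its components over nonreduced curves. We show that its multiplicities count stable pairs on a general deformation of $K_S$, in which all curves of bounded degree are rigid.

Section~\ref{sec:review} reviews conormal cycles and stable pairs. Section~\ref{sec:deform} constructs the deformation. In Section~\ref{sec:compute} we compute the characteristic cycle and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:secant}. Theorems~\ref{thm:poly} and~\ref{thm:sharp} are proved in Section~\ref{sec:threshold}. Appendix~\ref{app} lists the first polynomials.

\subsection*{Earlier Approaches: Hilbert Schemes vs.\ Stable Pairs}

The use of Hilbert schemes and of the variable $t$ to count nodal curves is due to M.~Kool, V.~Shende and R.~Thomas \cite{KST}. Over reduced curves, the link with conormal varieties belongs to the theory of higher discriminants of L.~Migliorini and V.~Shende \cite{MS}. The range $\delta+k\le2d-2$ of Theorem~\ref{thm:poly} involves only reduced curves, and is within reach of the methods of \cite{KS,MS,La}. Our other statements require control of nonreduced curves.

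At the other end of the list, $N_{\delta,2\delta}(d)$ is the top Segre number of $\cO(d)^{[\delta]}$. G.~Ellingsrud and S.~A.~Str\o mme \cite{ES} computed it for $\delta\le8$. A formula for all $\delta$ was conjectured by M.~Lehn and proved in \cite{Vo,MOP}. These numbers give secant degrees for $d\ge\delta-1$. For smaller $d$ we know only of isolated cases; see \cite{LO}. Corollary~\ref{cor:secant} replaces this linear range of $\delta$ by the full quadratic range.

Threefolds like those of Section~\ref{sec:deform} were introduced by F.~Ferrari \cite{Fe}. Our description of their stable pairs adapts the ADHM sheaves of D.-E.~Diaconescu \cite{Di} and the critical charts of T.~Kinjo and N.~Masuda \cite{KM}. D.~Maulik and J.~Shen \cite{MaS} used functions on a Hitchin base in a related way.

\subsection*{What Remains Open}

We do not determine all polar degrees when $d$ is composite and $\delta>d(d+3)/6$. The identity \eqref{eq:cclog} behind Theorem~\ref{thm:main} holds in all cases. However, it contains contributions of multiples of rigid curves of positive genus, which we bound but do not evaluate.

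\section{Conormal Cycles and Stable Pairs}\label{sec:review}

\subsection*{Conormal Cycles}

Let $M$ be a smooth variety. For a subvariety $W$, let $T^*_WM$ be the closure of the conormal bundle of its smooth locus. A constructible function $\alpha$ has a \emph{characteristic cycle} $\Ch(\alpha)$, defined by linearity and the rule $\Ch\big((-1)^{\dim W}\mathrm{Eu}_W\big)=[T^*_WM]$. Here $\mathrm{Eu}_W$ is the local Euler obstruction. We use two standard facts \cite{Sa}, \cite[Chapter IX]{KaS}.

\begin{itemize}
\item[(C1)] $\Ch(\alpha\boxtimes\beta)=\Ch(\alpha)\times\Ch(\beta)$.
\item[(C2)] Let $f\colon M\to M'$ be proper on the support of $\alpha$, and define $f_*\alpha$ by weighted Euler characteristics of fibers. Pull $\Ch(\alpha)$ back to $M\times_{M'}T^*M'$ by the refined Gysin map, and push it forward to $T^*M'$. The image of the support has dimension at most $\dim M'$, and the resulting cycle is $\Ch(f_*\alpha)$.
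\end{itemize}

For a conic cycle $\Lambda$ in $T^*M$, let $c(\Lambda)$ be its intersection with the zero section, taken equivariantly for the scaling of the fibers, with the equivariant parameter $\hbar$ set to $1$. Up to signs, $c(\Ch\alpha)$ is MacPherson's Chern class of $\alpha$. It is compatible with products and with proper pushforward.

For $V\subset\PP^r$ of codimension $c$, R.~Piene's formula \cite{Pi} for the Chern--Mather class reads
\begin{equation}\label{eq:piene}
c(T^*_V\PP^r)=(1-H)^{r+1}\sum_k\mu_k(V)\,s^{c+k},\qquad s=\frac H{1-H}.
\end{equation}
Extracting a coefficient gives
\begin{equation}\label{eq:extract}
\mu_k(V)=\int_{\PP^r}\frac{H^a}{(1-H)^{a+2}}\;c(T^*_V\PP^r),\qquad a=\dim V-k.
\end{equation}

Pushforward along the addition maps $B_d\times B_e\to B_{d+e}$ defines a convolution product $\alpha*\beta$. Addition pulls $H$ back to $H_1+H_2$. Therefore
\begin{equation}\label{eq:hom}
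\alpha\longmapsto\int e^{uH}c(\Ch\alpha)
\end{equation}
takes convolutions to products.

\subsection*{Stable Pairs}

A \emph{stable pair} on a threefold is a pure one-dimensional sheaf $F$ with proper support, together with a section whose cokernel has finite length \cite{PT1}. The space $P_{d,n}$ is projective and has a symmetric obstruction theory. The Fitting divisor of the direct image of $F$ on $S$ defines a morphism $\pi\colon P_{d,n}\to B_d$.

We recall the properties of K.~Behrend's constructible function $\nu$ on a scheme $P$ \cite[\S\S1, 4]{Be}.

\begin{itemize}
\item[(B1)] It depends only on the local scheme structure. It is multiplicative in products, and equals $(-1)^{\dim P}$ at smooth points.
\item[(B2)] If $P\subset M$ has a symmetric obstruction theory, then the obstruction cone in $\Omega_M|_P$ has cycle $\Ch(\nu)$. For the critical scheme of a function on $M$, this cone is the normal cone.
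\item[(B3)] If in addition $P$ is projective, then $\deg[P]^{\vir}=\chi(P,\nu)$.
\end{itemize}

Let $\varphi_{d,n}=\pi_*\nu$. This is a $PGL_3$-invariant constructible function on $B_d$.

\begin{lemma}\label{lem:class}
We have $\pi_*[P_{d,n}]^{\vir}=c(\Ch\varphi_{d,n})$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the character by which $\CC^*$ scales the fibers of $K_S$. Embed $P=P_{d,n}$ equivariantly in some $M=\PP^m\times B_d$. By equivariant Serre duality the obstruction sheaf is $\Omega_P\otimes\kappa$. By (B2), the equivariant virtual class is the intersection of $\Ch(\nu)\subset T^*M\otimes\kappa$ with the zero section. Now apply (C2) to $M\to B_d$. All maps involved are equivariant, and $\CC^*$ acts on $T^*B_d\otimes\kappa$ by scaling.
\end{proof}

To evaluate these classes we localize, as in \cite{PT2}. A \emph{chain} is a sequence $J_0\supseteq J_1\supseteq\dots\supseteq\cO_S$ of coherent subsheaves of the sheaf of rational functions, with $J_i=\cO_S$ for large $i$. Thus $J_i=I_{Z_i}(C_i)$, for a curve $C_i$ of some degree $d_i\ge0$ and a finite subscheme $Z_i\subset C_i$.

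Dualizing $\cO_S\to J_i$ gives a stable pair $F_i$ on $S$ of class $1-J_i^\vee$, and this correspondence is an isomorphism of moduli spaces \cite[Appendix B]{PT3}. A $\CC^*$-fixed pair on $K_S$ is a graded module $\bigoplus_{i\ge0} F_i\otimes K_S^{-i}$. Here the $F_i$ are stable pairs on $S$, and the maps $F_i\to F_{i+1}$ preserve the sections. So the $\CC^*$-fixed pairs are exactly the chains. For a chain, $\pi=\sum C_i$ and
\begin{equation}\label{eq:dn}
d=\sum_i d_i,\qquad n=\sum_i\Big(\operatorname{length}Z_i+3id_i-\frac{d_i(d_i-3)}2\Big).
\end{equation}

Call a chain \emph{monomial} if it is invariant under the diagonal torus $\mathbf T\subset GL_3$. For a monomial chain $J$, put in equivariant $K$-theory
\[
F=\sum_i(1-J_i^\vee)(\kappa K_S)^{-i},\qquad R_J=\chi_S(F)-\chi_S(F,F).
\]
Let $H_J$ be minus the weight of the equation of $\sum C_i$. For a virtual representation, $e(\cdot)$ denotes the product of its weights, with multiplicities as exponents.

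\begin{proposition}\label{prop:sum}
The sum
\[
\sum_J H_J^{\,i}\;e\big(\kappa R_J^\vee-R_J\big),
\]
taken over the finitely many monomial chains satisfying \eqref{eq:dn}, is a polynomial in the equivariant parameters. Its value when $\hbar=1$ and the parameters of $\mathbf T$ vanish is $\int_{[P_{d,n}]^{\vir}}H^i$.
\end{proposition}

\begin{proof}
The scheme of chains embeds in a product of spaces $B_e\times S^{[m]}$, so its $\mathbf T$-fixed points are isolated and reduced. The virtual tangent space is $\chi(F)+\chi(F,\cO)-\chi(F,F)$, computed on the threefold. By Serre duality, the middle term is $-\kappa\chi_S(F)^\vee$, and
\[
\chi(F,F)=\chi_S(F,F)-\chi_S(F,F\otimes\kappa K_S)=\chi_S(F,F)-\kappa\chi_S(F,F)^\vee .
\]
So the virtual tangent space is $R_J-\kappa R_J^\vee$. The claim follows from virtual localization \cite{GP} on the projective scheme $P_{d,n}$.
\end{proof}

\section{Deforming the Canonical Bundle}\label{sec:deform}

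Fix an integer $d_0$; in this section $d\le d_0$. Let $U$ be the complement of a point in $S$. It is the total space of $\cO(1)$ over $\PP^1$, and $K_U$ is the pullback of $\cO(-3)$. Choose an affine coordinate $x$ on $\PP^1$ and a fiber coordinate $y$ over the affine line. Put
\[
\EE=\operatorname{span}\{x^{-i}y^j:1\le i,j\le2d_0+1\},\qquad \A=\EE^*,
\]
so that $T^*\A=\A\times\EE$.

Let $B_d^\circ\subset B_d$ be the affine space of curves contained in $U$. A curve $C\in B_d^\circ$ with sheets $y_1(x),\dots,y_d(x)$ defines the point
\[
E\longmapsto\Res_{x=0}\sum_jE(x,y_j(x))\,dx
\]
of $\A$. The coefficients of the first $d$ power sums of the $y_j$ are coordinates on $B_d^\circ$, so this is a closed embedding $B^\circ_d\subset\A$. It turns addition of divisors into addition of vectors.

For $E\in\EE$, let $Y_E\to U$ be the following $K_U$-torsor. Its local sections are the $2$-forms $\omega$, regular off the fiber $x=0$, such that $\omega-\partial_yE\,dx\wedge dy$ is regular along that fiber. The threefold $Y_E$ has trivial canonical bundle, and $Y_0=K_U$.

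For a curve $C\subset U$ of degree $e\le2d_0$, the class of $Y_E|_C$ defines a linear map
\begin{equation}\label{eq:onto}
\EE\longrightarrow H^1(C,K_U|_C)=\bigoplus_{j<e}H^1(\PP^1,\cO(-3-j))\,y^j .
\end{equation}
It is surjective, since the $j$th summand is spanned by the polar parts $x^{-1},\dots,x^{-j-2}$.

\subsection*{Curves in $Y_E$}

Consider the divisors $\sum m_iC_i$ whose distinct integral components have prescribed multiplicities $m_i$, degrees $e_i$ and geometric genera $g_i$. We call the closure $W\subset B_d$ of such a set a \emph{stratum}. By \cite{Ha} and \cite[Propositions 2.1 and 2.2]{CH}, $W$ is irreducible of dimension $\sum(3e_i+g_i-1)$, and its general member has nodal support. The strata with all $m_i=1$ are the components of the Severi varieties. We write $T^*_W\A$ for the conormal variety of $W\cap B_d^\circ$ in $\A$.

For $C\in B_d^\circ$, let $f\colon X\to U$ be the normalization of $C_{\red}$. Define the constructible set
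\[
\Sigma_d=\{(C,E)\in B_d^\circ\times\EE:\ f\text{ lifts to }Y_E\}.
\]

\begin{lemma}\label{lem:sigma}
Every complete integral curve in $Y_E$ is the image of the unique lift of the normalization of its projection. The set $\Sigma_d$ has dimension $\dim\EE$, and the components of that dimension of its closure are the varieties $T^*_W\A$.
\end{lemma}

\begin{proof}
A complete curve in $Y_E$ gives a section of the torsor over a finite cover of the normalization $X$ of its projection. Averaging gives a section over $X$. Since $K_U$ has negative degree on every cover of $X$, sections are unique. This proves the first claim.

The map $H^1(C_{\red},K_U)\to H^1(X,f^*K_U)$ is surjective, and its target has dimension $\sum(3e_i+g_i-1)$. By \eqref{eq:onto}, the fiber of $\Sigma_d$ over a divisor of the type defining $W$ is therefore a linear space of codimension $\dim W$ in $\EE$.

Let $C$ be general in $W$, and let $\cN=K_X\otimes f^*K_U^{-1}$ be the normal bundle of $f$. The tangent space of $W$ at $C$ is the image of $H^0(\cN)$. The derivative of the linear function $E$ along $\eta\in H^0(\cN)$ is $\Res\sum_j\partial_yE(x,y_j)\,\dot y_j\,dx$. Up to sign, this is the sum over components of $m_i$ times the Serre pairing of $\eta$ with $f^*[Y_E]$. Hence the fiber of $\Sigma_d$ over $C$ is the conormal space of $W$.
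\end{proof}

\begin{lemma}\label{lem:rigid}
Every $T^*_W\A$ dominates $\EE$. For general $E$ there are finitely many $C$ with $(C,E)\in\Sigma_d$, and each of them has the following properties.
\begin{enumerate}
\item The lift $X\to Y_E$ is an embedding.
\item Its normal bundle $\cV$ satisfies $H^0(\cV)=H^1(\cV)=0$.
\item On a component of genus $g$, every line subbundle of $\cV$ has degree at most $(g-1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1)--(3) at a general point $(C,E)$ of $T^*_W\A$. By (2), the curve $X$ then persists under all small deformations of $E$, which gives dominance. The rest follows from the dimension count in Lemma~\ref{lem:sigma}.

The curve $C_{\red}$ is nodal, so the lift is an immersion. It identifies the two branches at a node only if $Y_E$ is trivial over the partial normalization retaining that node. On this curve $h^1(K_U)$ is one more than on $X$. By \eqref{eq:onto}, this is a nontrivial condition on $E$, and (1) follows.

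There is an extension
\[
0\to f^*K_U\to\cV\to\cN\to0 .
\]
Its class $\xi\in H^1(f^*K_U\otimes\cN^{-1})=H^0(\cN^2)^*$ depends linearly on $E$, and only on the torsor over $2C_{\red}$. Let $b$ be an equation of $C_{\red}$. A torsor over $2C_{\red}$ with cocycle $b\cdot h$ has extension class $h\,db$. The resulting map
\[
H^1\big(C_{\red},K_U(-C_{\red})\big)\to H^1\big(X,f^*K_U\otimes\cN^{-1}\big)
\]
is surjective, because the map of sheaves is generically an isomorphism. By \eqref{eq:onto} for $2C_{\red}$, the class $\xi$ is therefore general.

The connecting map $H^0(\cN)\to H^1(f^*K_U)=H^0(\cN)^*$ is the bilinear form $\xi(\eta\eta')$. This form is nondegenerate when $\xi$ is a sum of evaluations at $h^0(\cN)$ points imposing independent conditions. Hence it is nondegenerate for general $\xi$, which proves (2).

For (3) we work on one component. The subbundle $f^*K_U$ has degree at most $-3$. Any other line subbundle is $\cN(-D)$, for an effective divisor $D$ such that $\xi$ vanishes on $H^0(\cN^2(-D))$. For fixed $\deg D$, such functionals form a set of dimension at most $2\deg D$. As $\xi$ is general,
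\[
2\deg D\ge h^0(\cN^2)=2\deg\cN-g+1,
\]
which is (3).
\end{proof}

From now on, ``general $E$'' also means that the $T^*_W\A$ are disjoint, finite and \'etale over a neighborhood of $E$, and exhaust $\Sigma_d$ there. Let $E$ be general, and let $X\subset Y_E$ be an integral curve of degree $e$ and genus $g$. For $me\le d_0$, the stable pairs with support cycle $mX$ form an open and closed part of the moduli space of pairs on $Y_E$. Let $Z_{X,m}(q)$ be the generating series of its $\nu$-weighted Euler characteristics, with $q$ recording $\chi(F)$.

\begin{lemma}\label{lem:order}
We have $Z_{X,1}=t^{1-g}$. If $g=0$, then $\operatorname{ord}_qZ_{X,m}\ge2m-1$. If $g\ge1$, then $\operatorname{ord}_qZ_{X,m}\ge-\gamma_m(g-1)$, where $\gamma_2=5/2$ and $\gamma_m=m(m+1)/2$ for $m\ne2$.
\end{lemma}

\begin{proof}
For $m=1$ the moduli spaces are the symmetric powers of $X$ \cite[\S4.2]{PT1}. By (B1), $Z_{X,1}=q^{1-g}(1+q)^{2g-2}=t^{1-g}$.

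In general $\chi(F)\ge\chi(\cO_Z)$, where $Z$ is the Cohen--Macaulay support of $F$. Filter $\cO_Z$ by the saturations of the powers of the ideal of $X$. The $j$th graded piece is a vector bundle on $X$, of some rank $r_j$, and it receives a generically surjective map from $\operatorname{Sym}^j\cV^\vee$. We have $r_0=1$ and $\sum r_j=m$, and $r_j=0$ implies $r_{j+1}=0$.

By Lemma~\ref{lem:rigid}(2), $\cV$ is semistable of slope $g-1$. So $\operatorname{Sym}^j\cV^\vee$ is semistable of slope $j(1-g)$, and
\[
\chi(\cO_Z)\ge(1-g)\sum_j(j+1)r_j .
\]
The sum lies between $2m-1$ and $m(m+1)/2$. For $m=2$, Lemma~\ref{lem:rigid}(3) shows that the piece with $j=1$ has degree at least $(1-g)/2$. This gives $\chi(\cO_Z)\ge\frac52(1-g)$.
\end{proof}

\subsection*{A Critical Chart}

Fix $d$ and $n$, and let $\cP\to\EE$ be the relative moduli space of stable pairs on the threefolds $Y_E$.

\begin{lemma}\label{lem:chart}
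The map $\cP\to B_d^\circ\times\EE$ is projective. There are a smooth stack $\mathfrak X$ of finite type, a function $w$ on $\mathfrak X$ and a map $\pi\colon\mathfrak X\to\A$ such that $\cP$ is an open substack of the relative critical locus
\[
\{dw+d(E\circ\pi)=0\}\subset\mathfrak X\times\EE .
\]
On $\cP$, the map $\pi$ is the support map.
\end{lemma}

\begin{proof}
Complete $Y_E$ to a $\PP^1$-bundle over $U$. The divisor at infinity has normal bundle $K_U^{-1}$. So every complete curve meeting this divisor has positive intersection number with it. The pairs on $Y_E$ are therefore the pairs on the completion whose intersection number with this divisor is zero. Each of them is supported over its Fitting divisor $C$. The restriction of the completion to the universal curve is projective over $B_d^\circ\times\EE$. Hence $\cP$ is closed in a projective relative moduli space of pairs.

The map $Y_E\to\PP^1$ is affine. Pushing forward identifies a stable pair with the following data:
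\begin{itemize}
\item a vector bundle $\cF$ on $\PP^1$ of rank $d$ and Euler characteristic $n$;
\item sections $\Phi\in H^0(\End\cF(1))$ and $\sigma\in H^0(\cF)$;
\item a section $\Psi$ of $\End\cF(-3)$ over $\PP^1\setminus0$, with $\Psi-\partial_yE(x,\Phi)$ regular at $0$.
\end{itemize}
The conditions are that $[\Phi,\Psi]=0$, and that $\sigma$ generically generates $\cF$ under $\Phi$ and $\Psi$. This description holds in families.

Choose an open substack of finite type of the smooth stack of bundles on $\PP^1$ that contains all $\cF$ occurring in $\cP$. Choose $D=l\cdot[0]$ so large that $\cF(D)$, $\End\cF(D)$ and $\End\cF(1)(D)$ have no $H^1$ on this substack. Let $\mathfrak X$ be the vector bundle over it that parametrizes
\begin{gather*}
\Phi\in H^0(\End\cF(1)(D)),\qquad\sigma\in H^0(\cF(D)),\\
\psi\in H^0(\End\cF(-3)|_D),\qquad \rho\in H^0(\cF^\vee(-2)|_D).
\end{gather*}
Identifying $\cO(-2)$ with $K_{\PP^1}$, put
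\[
w=\Res_0\big(\tr(\psi\Phi)+\rho\sigma\big),\qquad E\circ\pi=\Res_0\tr E(x,\Phi)\,dx .
\]
We compute the critical equations. The bundles in the argument have cohomology in only one degree, so it is valid over any affine base.

Varying $\psi$ and $\rho$ says that $\Phi$ and $\sigma$ are regular at $0$.

Varying $\Phi$ says that the Laurent tail $\psi+\partial_yE(x,\Phi)$, taken modulo $x^l$, is orthogonal to $H^0(\End\cF(1)(D))$. By Serre duality, it is then the tail of a unique section $\Psi$ of $\End\cF(-3)$ over $\PP^1\setminus0$. In the same way, varying $\sigma$ says that $\rho$ extends uniquely to a global section, again denoted $\rho$.

Since $H^1(\End\cF(D))=0$, every first-order deformation of $\cF$ arises from a change of frame $1+\varepsilon a$ near $0$, where $a$ has a pole of order at most $l$. This changes $\Phi$ by $\varepsilon[a,\Phi]$ and $\sigma$ by $\varepsilon a\sigma$, and it preserves $E\circ\pi$. With $\psi$ and $\rho$ held constant in the local frame, the variation of $w$ is
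\[
\Res_0\tr\big(a\,([\Phi,\psi]+\sigma\rho)\big).
\]
Now $[\Phi,\Psi]+\sigma\rho$ is a global section of $\End\cF(-2)$, because $\Phi$ commutes with $\partial_yE(x,\Phi)$. The last critical equation says that this section vanishes on $D$. As $H^0(\End\cF(-2)(-D))=0$, that is equivalent to
\[
[\Phi,\Psi]+\sigma\rho=0 .
\]

This equation implies that $\rho$ kills every word in $\Phi$ and $\Psi$ applied to $\sigma$. Indeed, the trace argument of \cite[Proposition 2.8]{Na} works over any $\CC$-algebra. So $\rho=0$ on the open substack where $\sigma$ generically generates, and this open substack is $\cP$.
\end{proof}

\section{Computing Polar Degrees}\label{sec:compute}

Let $E$ be general. For each stratum $W$, choose a point $(\sum m_iC_i,E)$ of $T^*_W\A$, and let $X_i\subset Y_E$ be the curve over $C_i$. Put
\[
Z_W=\prod_iZ_{X_i,m_i}.
\]

\begin{theorem}\label{thm:cc}
For every $d\le d_0$,
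\[
\sum_nq^n\Ch(\varphi_{d,n})=\sum_{W\subset B_d}Z_W\,[T^*_WB_d].
\]
Moreover, if $\varphi_{d,n}|_{B_d^\circ}$ is regarded as a function on $\A$, its characteristic cycle is supported in $\Sigma_d$.
\end{theorem}

\begin{proof}
By $PGL_3$-invariance it suffices to work over $B_d^\circ\subset\A$. Let $M\subset\mathfrak X$ be the open substack with finite stabilizers. It is a smooth Deligne--Mumford stack. It contains the image of $\cP$, since stable pairs have no automorphisms. Choose an open $O\subset M\times\EE$ whose intersection with the relative critical locus is $\cP$, and put
\[
O'=\{(m,E,\tau)\in M\times\EE\times\CC:\ (m,\tau E)\in O\}.
\]

Let $\Gamma\subset T^*M\times\CC$ be the closure of the union of the graphs of $-dw/\tau$, for $\tau\ne0$. Its fiber at $\tau=0$ is the normal cone of the critical scheme of $w$. Take the refined pullback of $\Gamma$ along
\[
O'\to T^*M\times\CC,\qquad(m,E,\tau)\mapsto\big(d_m(E\circ\pi),\tau\big).
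\]
On the preimage of $\Gamma$ we have $dw+\tau\,d(E\circ\pi)=0$. So this preimage is closed in the base change of $\cP$ under $(E,\tau)\mapsto\tau E$. By Lemma~\ref{lem:chart} it is proper over $\A\times\EE\times\CC$. Let $\Lambda$ be the pushforward class, and $\Lambda_\tau$ its restriction to the fiber over $\tau$.

By (B2) and (C2), the support of $\Lambda$ at $\tau=0$ has dimension at most $\dim\EE$, and $\Lambda_0=\Ch(\varphi_{d,n})$. It does not matter here that $M$ may be a nonseparated stack. Indeed, the fiber $\cP_0$ also embeds in some $\PP^N\times\A$, and we can compare the two embeddings through $M\times\PP^N$. The compatibility of $\Ch(\nu)$ with the two projections is a local statement on $\cP_0$.

For $\tau\ne0$, the support lies in $\Sigma_d$, by Lemma~\ref{lem:sigma} and because $Y_{\tau E}\cong Y_E$. Hence $\Lambda$ is a class on $\Sigma'\times\CC$, for a closed set $\Sigma'$ of dimension $\dim\EE$. It follows that $\Lambda_0=\Lambda_1$ as cycles. Thus $\Ch(\varphi_{d,n})$ is supported on the image of $\cP$, which is a closed subset of $\A\times\EE$ contained in $\Sigma_d$. By Lemma~\ref{lem:sigma} it is a combination of the $T^*_W\A$.

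To find the coefficients, intersect $\Lambda_1$ with $\A\times\{E\}$. The result is the pushforward of the virtual class of the critical scheme $\cP_E$ of $w+E\circ\pi$. The part of $\cP_E$ over $\sum m_iC_i$ is open, closed and projective. By (B3), the coefficient of $T^*_W\A$ is its weighted Euler characteristic. The curves $X_i$ are disjoint by Lemma~\ref{lem:rigid}(1). So this part of $\cP_E$ is a disjoint union of products of moduli spaces of pairs on the cycles $m_iX_i$. Now (B1) gives $Z_W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d_0=d$ and work modulo $z^{d+1}$. Form
\[
\varphi=1+\sum_{e,n}z^eq^n\varphi_{e,n}
\]
in the convolution algebra. Restriction to the charts $B_e^\circ$ respects convolution.

By (C1) and (C2), the characteristic cycle of a convolution on $\A$ is obtained by taking the fiber product over $\EE$ and adding in $\A$. This has two consequences. First, the union of the sets $\Sigma_e$ is closed under this operation. So the characteristic cycle of every coefficient of $\log\varphi$ is a combination of conormal varieties of strata. Second, intersection with $\A\times\{E\}$, for general $E$, is a ring homomorphism to the monoid algebra of effective divisors.

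By Theorem~\ref{thm:cc}, this homomorphism sends $\varphi$ to
\[
\prod_{X\subset Y_E}\Big(1+\sum_{m\ge1}Z_{X,m}\,[mX]\Big),
\]
where $X$ runs over the integral curves and the powers of $z$ are suppressed. The logarithm of this product involves only multiples of single curves. Every $T^*_W\A$ meets $\A\times\{E\}$, so we can read off all coefficients:
\begin{equation}\label{eq:cclog}
[z^d]\,\Ch(\log\varphi)=\sum_{g=0}^pt^{1-g}\,[T^*_{V_{d,g}}B_d]+\sum_{\substack{me=d\\ m\ge2}}\ \sum_{h}L_{m,e,h}\,[T^*_{mV_{e,h}}B_d].
\end{equation}
Here $mV_{e,h}$ is the stratum of $m$-fold curves of degree $e$ and genus $h$. The series $L_{m,e,h}$ is the coefficient of $v^m$ in $\log(1+\sum_jZ_{X,j}v^j)$, for a curve $X$ of that degree and genus.

We claim that $t^{1-g}$ does not occur in any $L_{m,e,h}$. If $h=0$, then Lemma~\ref{lem:order} gives $\operatorname{ord}L_{m,e,0}\ge m>1-g$. This covers all terms with $e\le2$, and so settles the case of prime $d$.

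Now let $h\ge1$, so that $e\ge3$ and $h-1\le e(e-3)/2$. The sequence $\gamma_m$ is superadditive, so Lemma~\ref{lem:order} gives
\[
-\operatorname{ord}L_{m,e,h}\ \le\ \gamma_m\frac{e(e-3)}2\ \le\
\begin{cases}\frac5{16}\,d(d-6)&\text{if }m=2,\\[2pt] \frac13\,d(d-9)&\text{if }m\ge3.\end{cases}
\]
The hypothesis $\delta\le d(d+3)/6$ says that $g-1\ge\frac13d(d-6)$. Since $d\ge6$, the number $g-1$ exceeds both bounds unless $(d,g)=(6,1)$. That is the excluded case, and the claim follows.

Finally, apply the homomorphism \eqref{eq:hom} to $\log\varphi$. By Lemma~\ref{lem:class} the result is the series \eqref{eq:log}. Comparing coefficients of $z^dt^{1-g}$ gives
\[
n_{d,g,i}=\int H^i\,c(T^*_{V_{d,g}}B_d).
\]
The theorem follows from \eqref{eq:extract}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:secant}]
For $d\ge5$, the inequality $3\delta\le r$ implies $\delta\le p$. By Terracini's lemma, the dual of $\Sec_{d,\delta}$ is the closure of the set of curves singular at $\delta$ general points. E.~Arbarello and M.~Cornalba \cite{AC} proved that, under our hypotheses, the general such curve is irreducible with exactly $\delta$ nodes. These curves form a family of dimension at least $2\delta+(r-3\delta)=\dim V_{d,g}$. So the dual of $\Sec_{d,\delta}$ is $V_{d,g}$.

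Since $\dim\Sec_{d,\delta}=3\delta-1$ by \cite{AH}, biduality gives $\deg\Sec_{d,\delta}=\mu_{2\delta}(V_{d,g})$. The duals of the other components of $V^{d,\delta}$ are proper subvarieties of $\Sec_{d,\delta}$, so these components have $\mu_{2\delta}=0$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Threshold Values}\label{sec:threshold}

In degree $d$, we say that $q^n$ has \emph{cogenus} $n+p-1=n+d(d-3)/2$. A product of terms of degrees $d',d''$ and cogenera $\delta',\delta''$ has cogenus $\delta'+\delta''+d'd''$.

If $W$ is a component of $V^{d,\delta}$, then $Z_W=\prod t^{1-g_i}=t^{1-p+\delta}$. Call the other strata \emph{nonreduced}. Lemma~\ref{lem:class}, Theorem~\ref{thm:cc} and \eqref{eq:piene} give
\begin{equation}\label{eq:total}
\begin{split}
\sum_nq^n\pi_*[P_{d,n}]^{\vir}={}&(1-H)^{r+1}\sum_{\delta,k}N_k^{d,\delta}\,s^{\delta+k}\,t^{1-p+\delta}\\
&+\sum_{W\text{ nonreduced}}Z_W\,c(T_W^*B_d).
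\end{split}
\end{equation}

\begin{lemma}\label{lem:late}
If $W$ is nonreduced, every term of $Z_W$ has cogenus at least $2d-3$. Every chain with $J_1\ne\cO_S$ has cogenus at least $d+2$. Equality holds exactly when $C_1$ is a line, $C_2$ is empty, and all $Z_i$ are empty.
\end{lemma}

\begin{proof}
Consider a factor $Z_{X,m}$ with $m\ge2$, where $X$ has degree $e$ and genus $h$. Put $d'=me$. If $h=0$, then by Lemma~\ref{lem:order} its terms have cogenus at least
\[
3+\tfrac12d'(d'-3)=2d'-3+\tfrac12(d'-3)(d'-4)\ge2d'-3 .
\]
If $h\ge1$, then $e\ge3$, and the cogenus is at least
\[
\frac{d'(d'-3)}2-\frac{m(m+1)}2\cdot\frac{e(e-3)}2=\frac{d'(m-1)(e+3)}4 .
\]
This is at least $2d'$ unless $m=2$ and $e\in\{3,4\}$, where it equals $9$ or $14$. So it is always at least $2d'-3$. Factors with $m=1$ have nonnegative cogenus. Hence the terms of $Z_W$ have cogenus at least $2d'-3+d'(d-d')\ge2d-3$.

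By \eqref{eq:dn}, the cogenus of a chain is
\[
\sum_i\operatorname{length}Z_i+\sum_{i<j}d_id_j+3\sum_i id_i .
\]
If $d_1\ge1$, the middle sum is at least $d-1$. The remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Up to the factor $s^n$, the integrand of \eqref{eq:poly} is a multiplicative characteristic class. By \cite[Theorem 4.2]{EGL}, the logarithm of the sum is a linear combination of the Chern numbers $d^2$, $-3d$, $9$ and $3$, with coefficients independent of $d$. This proves the first claim.

We compute the left side of \eqref{eq:total} by $\CC^*$-localization. For a chain with $J_1=\cO_S$ and $\operatorname{length}Z_0=n$, we have
\[
R_J=\chi(J_0)-\chi(J_0,J_0)=TB_d+TS^{[n]}-\cO(d)^{[n]}\otimes\cO(H).
\]
Compare Proposition~\ref{prop:sum} with the Atiyah--Bott formula on $B_d\times S^{[n]}$. Fixed points with $Z_0\not\subset C_0$ contribute zero to the latter, because the last bundle has a trivial weight there. So the chains with $J_1=\cO_S$ contribute
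\[
q^{1-p}(1-H)^{r+1}\sum_nq^n\int_{S^{[n]}}c\big(T^*S^{[n]}\big)\prod_i\frac{H+\lambda_i}{1-H-\lambda_i}.
\]
With $H=s/(1+s)$, this is $t^{1-p}(1-H)^{r+1}$ times \eqref{eq:poly}.

Thus, for $\delta+k\le r$, the difference $N_k^{d,\delta}-N_{\delta,k}(d)$ has two sources: nonreduced strata, and chains with $J_1\neq\cO_S$. Both give classes supported on the locus of nonreduced curves. The curves containing a double curve of degree $e\le d/2$ have codimension $e(4d-5e+3)/2\ge2d-1$. So neither source affects the coefficient of $s^{\delta+k}$ if $\delta+k\le2d-2$.

If $d\ge\max(\delta-1,5)$, then $\delta+k\le3d+3\le r$ and $\delta<\min(d+2,2d-3)$. By Lemma~\ref{lem:late}, neither source affects the coefficient of $t^{1-p+\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Here $\delta=d+2<2d-3$ and $a=r-3\delta\ge0$. By Lemma~\ref{lem:late}, the only correction comes from the chains with $C_1=L$ a line, $C_0=L+C'$, and no points. They form the variety $G=B_1\times B_{d-2}$. Let $h$ and $\eta$ be its two hyperplane classes, so that $H=2h+\eta$.

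On $G$ we have $F=\cO_{C_0}+\kappa^{-1}\cO_L(-K_S)$. Classes of the form $A+\kappa A^\vee$ do not affect $R_J-\kappa R_J^\vee$. Modulo such classes, Serre duality gives
\begin{align*}
R_J&\equiv\chi(\cO_{C_0}(C_0))+\chi(\cO_L(L))-\chi(\cO_L(C_0))+\kappa^{-1}\mathcal D\\
&=TG+\kappa^{-1}\mathcal D,
\end{align*}
where $\mathcal D=H^0(\cO_L(C_0-K_S))$. With $b=\binom{d+4}2$, the bundle $\mathcal D$ has rank $d+3$ and class $b\,\cO(h+\eta)-(b-d-3)\,\cO(\eta)$. Also $\dim B_{d-2}=a+d+5$.

By Proposition~\ref{prop:sum} and \eqref{eq:extract}, the correction is $(-1)^{d+1}$ times
\[
\int_G\frac{H^a}{(1-H)^{a+2}}\,(1-h)^3(1-\eta)^{a+d+6}\Big(\frac{2-h-\eta}{1-h-\eta}\Big)^{b}\Big(\frac{1-\eta}{2-\eta}\Big)^{b-d-3}.
\]
Substitute $v=\eta/(1-\eta)$, and put $y=h(1+v)$. The integral becomes the coefficient of $h^2v^{a+d+5}$ in
\[
(v+2y)^a\,(1-h)^3\,(2+v-y)^b\,(2+v)^{d+3-b}\cdot(1-2y)^{-a-2}(1-y)^{-b}.
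\]
In the product of the first four factors, the coefficients of $1$, $h$ and $h^2$ are polynomials in $v$ of degree at most $a+d+3$. The coefficient of $1$ is monic of that degree. So the required coefficient is $[y^2]\,(1-2y)^{-a-2}(1-y)^{-b}$, which is positive.
\end{proof}

\begin{example}
Lehn's formula \cite{Vo,MOP} gives the Segre numbers $N_{8,16}(6)=3030$ and $N_{9,18}(7)=378235$. The corrections in Theorem~\ref{thm:sharp} are $-1545$ and $2860$. Hence
\[
\deg\Sec_{6,8}=1485,\qquad\deg\Sec_{7,9}=381095 .
\]
The first number agrees with the known value; see \cite{LO}.
\end{example}

\appendix
\section{Polar Node Polynomials for $\delta\le2$}\label{app}

Write
\[
\sum_{\delta,k}N_{\delta,k}(d)\,s^kt^\delta=\exp\sum_{\delta\ge1}Q_\delta(d,s)\,t^\delta .
\]
Evaluating \eqref{eq:poly} on $S$ and $S^{[2]}$ gives
\begin{align*}
Q_1={}&3(d-1)^2+3d(d-1)\,s+d^2s^2,\\
-2Q_2={}&(42d^2-117d+75)+(106d^2-270d+168)\,s\\
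&+(111d^2-249d+138)\,s^2+(54d^2-102d+48)\,s^3\\
&+(10d^2-15d+6)\,s^4 .
\end{align*}
At $s=0$ these are the polynomials $Q_1(d)$ and $Q_2(d)$ of \cite{Bl}. Since every $Q_\delta$ is quadratic in $d$, we obtain for all $\delta$
\[
\sum_kN_{\delta,k}(d)\,s^k=\frac{(3+3s+s^2)^\delta}{\delta!}\Big[d^{2\delta}-\frac{3\delta(2+s)}{3+3s+s^2}\,d^{2\delta-1}+\cdots\Big].
\]

For example, the variety of binodal quartics has polar degrees $225$, $580$, $621$, $324$ and $75$. By \eqref{eq:piene},
\[
n_{4,1,0}=\sum_k(-1)^k(13-k)N^{4,2}_k=231,
\]
which is the genus one, degree four Gopakumar--Vafa invariant of $K_S$.

\begin{thebibliography}{MOP}

\bibitem[AH]{AH} J.~Alexander and A.~Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995).

\bibitem[AC]{AC} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981).

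\bibitem[Be]{Be} K.~Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. \textbf{170} (2009).

\bibitem[Bl]{Bl} F.~Block, \emph{Computing node polynomials for plane curves}, Math. Res. Lett. \textbf{18} (2011); arXiv:1006.0218.

\bibitem[CH]{CH} L.~Caporaso and J.~Harris, \emph{Counting plane curves of any genus}, Invent. Math. \textbf{131} (1998).

\bibitem[Di]{Di} D.-E.~Diaconescu, \emph{Moduli of ADHM sheaves and the local Donaldson--Thomas theory}, J. Geom. Phys. \textbf{62} (2012).

\bibitem[EGL]{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem[ES]{ES} G.~Ellingsrud and S.~A.~Str\o mme, \emph{Bott's formula and enumerative geometry}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem[Fe]{Fe} F.~Ferrari, \emph{Planar diagrams and Calabi--Yau spaces}, Adv. Theor. Math. Phys. \textbf{7} (2003).

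\bibitem[FM]{FM} S.~Fomin and G.~Mikhalkin, \emph{Labeled floor diagrams for plane curves}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem[GP]{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999).

\bibitem[Ha]{Ha} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986).

\bibitem[KaS]{KaS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[KM]{KM} T.~Kinjo and N.~Masuda, \emph{Global critical chart for local Calabi--Yau threefolds}, Int. Math. Res. Not. (2024).

\bibitem[KS]{KS} S.~Kleiman and V.~Shende, \emph{On the G\"ottsche threshold}, with an appendix by I.~Tyomkin, in: A celebration of algebraic geometry, Amer. Math. Soc., 2013; arXiv:1204.6254.

\bibitem[KST]{KST} M.~Kool, V.~Shende and R.~Thomas, \emph{A short proof of the G\"ottsche conjecture}, Geom. Topol. \textbf{15} (2011).

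\bibitem[La]{La} T.~Laarakker, \emph{The Kleiman--Piene conjecture and node polynomials for plane curves in $\PP^3$}, Selecta Math. \textbf{24} (2018); arXiv:1710.02085.

\bibitem[LO]{LO} J.~M.~Landsberg and G.~Ottaviani, \emph{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. \textbf{192} (2013).

\bibitem[MOP]{MOP} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{The combinatorics of Lehn's conjecture}, J. Math. Soc. Japan \textbf{71} (2019).

\bibitem[MaS]{MaS} D.~Maulik and J.~Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi \textbf{9} (2021).

\bibitem[MS]{MS} L.~Migliorini and V.~Shende, \emph{Higher discriminants and the topology of algebraic maps}, Algebr. Geom. \textbf{5} (2018).

\bibitem[Na]{Na} H.~Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem[PT1]{PT1} R.~Pandharipande and R.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. \textbf{178} (2009).

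\bibitem[PT2]{PT2} R.~Pandharipande and R.~Thomas, \emph{The 3-fold vertex via stable pairs}, Geom. Topol. \textbf{13} (2009).

\bibitem[PT3]{PT3} R.~Pandharipande and R.~Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Pi]{Pi} R.~Piene, \emph{Cycles polaires et classes de Chern pour les vari\'et\'es projectives singuli\`eres}, in: Introduction \`a la th\'eorie des singularit\'es II, Hermann, 1988.

\bibitem[Sa]{Sa} C.~Sabbah, \emph{Quelques remarques sur la g\'eom\'etrie des espaces conormaux}, Ast\'erisque \textbf{130} (1985).

\bibitem[Tz]{Tz} Y.-J.~Tzeng, \emph{A proof of the G\"ottsche--Yau--Zaslow formula}, J. Differential Geom. \textbf{90} (2012).

\bibitem[Vo]{Vo} C.~Voisin, \emph{Segre classes of tautological bundles on Hilbert schemes of surfaces}, Algebr. Geom. \textbf{6} (2019).

\end{thebibliography}

\end{document}
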